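\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Cb}{\overline{C}}

\title{On canonically polarized $3$-folds with $K^3\le 2p_g-6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We describe the $3$-folds of general type in the whole region between the Noether line
$K^3=\frac43p_g-\frac{10}3$ and the line $K^3=2p_g-6$, with no assumption on the geometric genus or the Cartier index.
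If $K^3<2p_g-6$, then the $3$-fold has a pencil of $(1,2)$-surfaces, unless its canonical model is a hypersurface
$X_{16}\subset\PP(1,1,1,3,8)$ or $X_{20}\subset\PP(1,1,1,4,10)$.
On the line $K^3=2p_g-6$ the only further $3$-folds are double covers of varieties of minimal degree.
The Gorenstein $3$-folds in the region are classified up to isomorphism. Those with $K^3<2p_g-6$ satisfy
$K^3=\frac43p_g+\frac{10}3(q-1)$, so all the regular ones lie on the Noether line.
\end{abstract}

\section{Introduction}
The ground field is $\CC$. A \emph{canonical $3$-fold} is a projective $3$-fold with canonical singularities and ample canonical divisor.
A \emph{$(1,2)$-surface} is a smooth projective surface of general type with volume $1$ and $p_g=2$.
A $3$-fold \emph{has a pencil of $(1,2)$-surfaces} if one of its resolutions is fibred over a curve with such a surface as general fiber.

Minimal surfaces of general type satisfy Noether's inequality $K^2\ge2p_g-4$, and the equality case was settled by Horikawa \cite{Hor}.
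The direct analogue for $3$-folds is $K^3\ge2p_g-6$.
Kobayashi \cite{Kob} proved it when the canonical map is generically finite, and discovered that it fails in general.
His examples lie on the \emph{Noether line} $K^3=\frac43p_g-\frac{10}3$.
It is now known that no canonical $3$-fold lies below this line (\cite{CC}, \cite{CCJ}, \cite{CHJ}).

Y.~Chen and Y.~Hu \cite{CH} considered canonical $3$-folds on the Noether line with $p_g\ge7$ and Gorenstein terminal singularities.
They obtained the locally factorial ones from double covers of $\PP^1$-bundles over Hirzebruch surfaces.
Coughlan and Pignatelli \cite{CP} recast these as \emph{simple fibrations} in $(1,2)$-surfaces, and found families missing from the list in \cite{CH}.
Hu and Zhang \cite{HZ} removed the hypothesis on the singularities for $p_g\ge11$.
They also produced a pencil of $(1,2)$-surfaces when $p_g\ge7$, the canonical image is a surface and $K^3<\frac43p_g-2$.
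Coughlan, Hu, Pignatelli and Zhang \cite{CHPZ} then classified the $3$-folds of least volume for each $p_g\ge5$; these have $K^3\le\frac43p_g-3$.

Each of these results concerns a strip of bounded width along the Noether line. Here we treat the entire region $K^3\le2p_g-6$.
We begin with the models that occur.
Let $B$ be a smooth projective curve of genus $q$, let $W$ be a vector bundle of rank $2$ and degree $d$ on $B$,
and let $a=(a_2,\dots,a_5)$ with $a_i\in H^0(B,\Sym^{2i}W)$. Give $W$, $y$, $z$ the degrees $1$, $2$, $5$ and set
\begin{equation}\label{eq:model}
X(W,a):=\operatorname{Proj}_B\ \Sym(W)[y,z]/(z^2-y^5-a_2y^3-a_3y^2-a_4y-a_5).
\end{equation}
We call $X(W,a)$ \emph{admissible} if it has canonical singularities, $d\ge q+2$ and, when $q=0$, both summands of $W$ have degree at least $2-d$.

\begin{thm}\label{thm:example}
An admissible $X(W,a)$ is Gorenstein, has irregularity $q$ and satisfies
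$p_g=3d+2q-2$ and $K^3=4d+6q-6\le 2p_g-6$. Its canonical divisor is nef and big, and is ample if $q\ge1$.
For all $q\ge0$ and $d\ge q+3$ there is a smooth admissible $X(W,a)$ with ample canonical divisor.
\end{thm}

These are Gorenstein simple fibrations in the sense of \cite{CP}.
For $q=0$ they are studied in \cite{Kob}, \cite{CH} and \cite{CP}, and for $q=1$ in \cite{HZ2}.
The main results of the article are the next two theorems, which show that there is almost nothing else.

\begin{thm}\label{thm:main}
Let $X$ be a canonical $3$-fold with $K_X^3\le2p_g(X)-6$. Exactly one of the following holds.
\begin{enumerate}[\upshape (a)]
\item $X$ has a pencil of $(1,2)$-surfaces. In this case $X$ is birational to a $3$-fold of the form \eqref{eq:model}.
\item $X$ is a hypersurface of degree $16$ in $\PP(1,1,1,3,8)$, with $p_g(X)=6$ and $K_X^3=\frac{16}3$.
\item $X$ is a hypersurface of degree $20$ in $\PP(1,1,1,4,10)$, with $p_g(X)=10$ and $K_X^3=\frac{27}2$.
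\item $K_X^3=2p_g(X)-6$, and $|K_X|$ is base point free and defines a finite double cover of a $3$-fold of degree $p_g(X)-3$ in $\PP^{p_g(X)-1}$.
\end{enumerate}
\end{thm}

Thus Kobayashi's inequality holds for every $3$-fold without a pencil of $(1,2)$-surfaces, apart from exactly two families.
Both families exist, and case (d), which goes back to \cite{Kob}, occurs for every $p_g\ge4$ (Remark~\ref{rem:others}). So the inequality is optimal.

\begin{thm}\label{thm:classification}
The Gorenstein canonical $3$-folds with $K^3\le2p_g-6$ are those in Theorem~\ref{thm:main}~{\upshape(d)} and the canonical models of the admissible $3$-folds $X(W,a)$.
In particular, a Gorenstein canonical $3$-fold $X$ with $K_X^3<2p_g(X)-6$ satisfies
\[K_X^3=\tfrac43p_g(X)+\tfrac{10}3\,(q(X)-1).\]
\end{thm}

\begin{cor}\label{cor:geography}
Consider Gorenstein minimal $3$-folds of general type.
\begin{enumerate}[\upshape (a)]
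\item The pairs $(p_g,K^3)$ with $K^3<2p_g-6$ that occur are exactly $(3d+2q-2,\,4d+6q-6)$ with $q\ge0$ and $d\ge q+3$.
No regular one satisfies $\frac43p_g-\frac{10}3<K^3<2p_g-6$.
\item For given $p_g\ge4$, the least value of $K^3$ is $\min\{2p_g-6,\ \frac43p_g+\frac{10}3(j-1)\}$, where $j\in\{0,1,2\}$ and $j\equiv1-p_g \pmod 3$.
\end{enumerate}
The same statements hold for smooth $3$-folds with ample canonical divisor.
\end{cor}

Theorem~\ref{thm:main} is proved in Section~3, except for the birational model in (a).
The essential case is that of a two-dimensional canonical image, and we start from the restriction inequality of \cite{CCJ}.
Adjunction theory reduces the problem to scrolls and to two Veronese surfaces.
Scrolls are handled with an Okounkov body, and for the Veronese surfaces we compute a graded ring of $X$.
Section~4 contains the birational model and the proof of Theorem~\ref{thm:classification}.

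For a non-Gorenstein $X$ in case (a), our description is only birational.
The fibration need not be simple (see the examples of index three in \cite{CHPZ}), and we do not classify its singular fibers.

\section{Examples}
Let $X=X(W,a)$, let $f\colon X\to B$ be the projection, with fiber $F$, and put $\lambda:=\det W$.
Locally over $B$, $X$ is a hypersurface of degree $10$ in $B\times\PP(1,1,2,5)$ that misses the singular locus.
Hence $X$ is Gorenstein, $\O_X(1)$ is invertible, $f_*\O_X(1)=W$ and $R^1f_*\O_X=0$. By adjunction,
\[\omega_X=\O_X(1)\otimes f^*(\omega_B\otimes\lambda).\]
In the ambient $4$-fold, the equations $y=z=0$ define the ruled surface $\PP_B(W)$, on which $\O(1)$ restricts to the tautological class $L$.
As $L^2=d$, we get $\O_X(1)^3=d$. Also $\O_X(1)^2F=1$. Therefore
\begin{equation}\label{eq:invariants}
K_X^3=4d+6q-6,\qquad h^0(\omega_X)=3d+2q-2+h^0((\lambda\otimes W)^\vee),\qquad h^1(\O_X)=q.
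\end{equation}

\begin{lem}\label{lem:quotient}
Assume that $X$ has canonical singularities and $d>0$. Let $e$ be the degree of a quotient line bundle of $W$.
\begin{enumerate}[\upshape (a)]
\item We have $e>-d$. Consequently $p_g(X)=3d+2q-2$.
\item If $e<0$, then $X$ contains a curve of canonical degree $e+d+2q-2$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $e<0$. The quotient defines a section $s\subset\PP_B(W)$ with $Ls=e$ and $s^2=2e-d$.
Regard $a_i$ as a section of $2iL$. If $a_i\ne0$ vanishes to order exactly $j$ along $s$, then $(2iL-js)s\ge0$, that is,
$j\ge 2i|e|/(2|e|+d)$. In particular every $a_i$ vanishes on $s$. So $s\subset X$, which gives (b).

If $e\le-d$, then $j\ge2i/3$. On each fiber, every term $a_iy^{5-i}$ then has multiplicity at least $5-i/3>3$ at the point of $s$.
The branch curve has a point of multiplicity at least $4$, whereas the general fiber has Du Val singularities.
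Hence $e>-d$, and so $h^0((\lambda\otimes W)^\vee)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
The invariants are given by \eqref{eq:invariants} and Lemma~\ref{lem:quotient}. They satisfy $K_X^3>0$ and
\begin{equation}\label{eq:difference}
K_X^3-(2p_g(X)-6)=2(q+2-d).
\end{equation}
Put $\mu:=\omega_B\otimes\lambda$. Then $2K_X$ is the pullback of the tautological class under the finite morphism
$X\to\PP_B(\Sym^2(\mu\otimes W)\oplus\mu^2)$.
If $q\ge1$, then $\mu$, $\mu\otimes W$ and all quotient line bundles of $\mu\otimes W$ have positive degree, so $K_X$ is ample.
If $q=0$, then $\mu$ and $\mu\otimes W$ are nef by admissibility, and so is $K_X$.

For $d\ge q+3$, let $W$ be a sum of line bundles of degrees $\lfloor d/2\rfloor$ and $\lceil d/2\rceil$.
Then $\mu$ and $\mu\otimes W$ are ample. The summands of $\Sym^{10}W$ have degree at least $2q$, so $|10L|$ is base point free.
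If $a_2=a_3=a_4=0$ and $a_5$ defines a smooth curve, then $X$ is smooth.
\end{proof}

\begin{rem}
The base locus of $\O_X(1)$ over $B$ is a section of $f$.
Its blowup is the double cover of $\PP(\O\oplus\O(-2L))\to\PP_B(W)$ branched along the quintic in \eqref{eq:model} and the section at infinity (cf.~\cite[Section~5]{CP}).
For $B=\PP^1$ this is the construction of \cite{Kob} and \cite{CH}.
\end{rem}

\begin{rem}\label{rem:others}
The hypersurfaces
\[\{z^2=x_0y^5+x_0^{16}+x_1^{16}+x_2^{16}\}\subset\PP(1,1,1,3,8),\qquad \{z^2=y^5+x_0^{20}+x_1^{20}+x_2^{20}\}\subset\PP(1,1,1,4,10)\]
are quasi-smooth. Each has one singular point, of type $\frac13(1,1,2)$ and $\frac12(1,1,1)$ respectively.
Their canonical sheaves are $\O(2)$ and $\O(3)$, so they realize cases (b) and (c) of Theorem~\ref{thm:main}.

For $p\ge4$, let $T\subset\PP^{p-1}$ be $\PP^3$, a smooth quadric, or a balanced rational normal $3$-fold scroll, with hyperplane class $H$.
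Then $|2(H-K_T)|$ is base point free.
The double cover branched along a general member is smooth, and its canonical divisor is the pullback of $H$. It has $p_g=p$ and $K^3=2p-6$.
\end{rem}

\section{The canonical map}
In this section $X$ is a canonical $3$-fold with $K_X^3\le2p_g-6$, where $p_g:=p_g(X)$. In particular $p_g\ge4$.

\subsection{Setting}
Let $\pi\colon Y\to X$ be a resolution that factors through a minimal model and on which the movable part $|M|$ of $|K_Y|$ is base point free.
We replace $Y$ by higher models whenever convenient. Put $N:=\pi^*K_X$ and write
\[K_Y=M+G,\qquad N=M+Z,\qquad 0\le Z\le G.\]
Here $G$ is integral and $Z$ is a $\QQ$-divisor. The following known results hold for any canonical $3$-fold.

\begin{prop}\label{prop:known}
Let $S\subset Y$ be a smooth irreducible surface that is a general member of a base point free linear system, or a general fiber of a fibration $Y\to B$ onto a curve.
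Let $\sigma\colon S\to S_0$ be its minimal model.
\begin{enumerate}[\upshape (a)]
\item {\upshape(\cite[Theorem~A]{Kaw})} The map $H^0(Y,m(K_Y+S))\to H^0(S,mK_S)$ is surjective for $m\ge2$.
\item {\upshape(\cite[Corollary~2.3]{CCJ})} If $\alpha>0$ and $N-\alpha S$ is pseudo-effective, then so is $N|_S-\frac{\alpha}{\alpha+1}\sigma^*K_{S_0}$.
\item {\upshape(\cite[Lemma~3.2]{CCJ})} Let $S$ be a fiber. A relative minimal model of $Y$ over $B$ has nef canonical divisor if and only if $N|_S=\sigma^*K_{S_0}$. This holds if $g(B)>0$.
\end{enumerate}
\end{prop}

In \cite{CCJ}, (b) is stated for $\QQ$-effective divisors. As $N$ is big, our form follows by approximating $\alpha$ from below.
In the situation of (b) we obtain
\begin{equation}\label{eq:basic}
K_X^3\ge\alpha N^2S\ge\frac{\alpha^3}{(\alpha+1)^2}K_{S_0}^2>(\alpha-2)K_{S_0}^2.
\end{equation}
We also use a special case of \cite[Theorem~A]{FKL}. For $\QQ$-divisors $P$ and $E$ on a smooth projective variety,
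\begin{equation}\label{eq:FKL}
P\text{ nef and big},\quad E\ge0,\quad \vol(P-E)=\vol(P)\quad\Longrightarrow\quad E=0.
\end{equation}

The next two lemmas are essentially due to Kobayashi \cite{Kob} and to Chen, Chen and Jiang \cite[Section~4]{CCJ}.
We include proofs because we need the boundary case $K_X^3=2p_g-6$.

\begin{lem}\label{lem:dim3}
If the canonical image has dimension $3$, then Theorem~\ref{thm:main}~{\upshape(d)} holds.
\end{lem}
\begin{proof}
Let $C$ be the intersection of two general members of $|M|$. Then $K_C\ge3M|_C$, and the image of $H^0(M)$ in $H^0(M|_C)$ has dimension $p_g-2$.
Clifford's theorem gives $K_X^3\ge M^3\ge2(p_g-3)$, so equality holds throughout.
Hence $C$ is hyperelliptic and $|M|$ cuts out $(p_g-3)g^1_2$ on it. The canonical map thus has degree $2$ and its image has degree $p_g-3$.
By \eqref{eq:FKL}, $Z=0$. So the ample system $|K_X|$ is base point free.
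\end{proof}

\begin{lem}\label{lem:dim1}
If the canonical image is a curve, then $|K_X|$ is composed with a pencil of $(1,2)$-surfaces.
\end{lem}
\begin{proof}
Let $f\colon Y\to B$ be the induced fibration, $F$ a general fiber and $\sigma\colon F\to F_0$ its minimal model.
Then $p_g(F)>0$ and $N-(p_g-1)F$ is pseudo-effective. By \eqref{eq:basic}, $K_{F_0}^2=1$, so $p_g(F)\le2$.

Suppose that $p_g(F)=1$. By \cite{Cat}, $F_0$ is simply connected and $|2K_{F_0}|$ defines a morphism of degree $4$ onto $\PP^2$.
By \cite{Kol}, $R^1f_*\omega_Y=0$ and $R^2f_*\omega_Y=\omega_B$.
The line bundle $f_*\omega_Y$ has $h^1=0$ if $g(B)=0$, and $h^1\le1$ in general since $\deg f_*\omega_{Y/B}\ge0$ \cite{Fuj}.
So $\chi(\omega_Y)=\chi(f_*\omega_Y)+g(B)-1\ge p_g-1$. The plurigenus formula \cite{Reid} gives
\[P_2:=h^0(2K_X)\ge\tfrac12K_X^3+3\chi(\omega_Y)\ge\tfrac12K_X^3+3p_g-3.\]
We distinguish three cases according to the bicanonical image.

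If it is a $3$-fold, then $|2K_Y|$ cuts out the complete system $|2K_F|$. The bicanonical map therefore has degree at least $4$.
Hence $8K_X^3\ge4(P_2-3)$, and $K_X^3\ge2p_g-4$.

If it is a surface, let $C$ be a component of a general fiber of the bicanonical map. It is a moving curve in $F$.
If $\sigma^*K_{F_0}C=1$, then parity and the Hodge index theorem give $\sigma(C)\equiv K_{F_0}$. Then $\sigma(C)\in|K_{F_0}|$, which is impossible as $p_g(F)=1$.
So $NC\ge2(p_g-1)/p_g$ by Proposition~\ref{prop:known}~(b). Now $4K_X^3\ge(P_2-2)NC$ yields
\[K_X^3\ge\frac{2(p_g-1)(3p_g-5)}{3p_g+1}>2p_g-6.\]

If it is a curve, then \eqref{eq:basic} applies with $\alpha=(P_2-1)/2$ and gives $K_X^3>2p_g-\frac{16}3$.

Each case contradicts the assumption on $X$.
\end{proof}

\subsection{Some basic results}
Assume from now on that the canonical image is a surface.
We may suppose that $M=\phi^*H$, where $\phi\colon Y\to\Sigma$ is a fibration onto a smooth surface, $H$ is big and base point free, and $h^0(H)=p_g$.
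We are free to blow up $\Sigma$. Let $C$ be a general fiber of $\phi$, let $b$ be the genus of a general member of $|H|$, and put
\[\delta:=H^2\ge p_g-2,\qquad \xi:=NC=ZC,\qquad \varepsilon:=\delta-4b-2.\]
Since $\xi\delta=NM^2\le K_X^3$, we have $\xi<2$.

\begin{lem}\label{lem:genus}
The curve $C$ has genus $2$.
\end{lem}
\begin{proof}
For general $S\in|M|$ we have $K_S\equiv2\delta C+G|_S$. By Proposition~\ref{prop:known}~(b),
\[2\delta\,\sigma(C)^2\le K_{S_0}\sigma(C)\le2\xi<4.\]
As $\delta\ge2$, we get $\sigma(C)^2=0$. So $C$ misses the exceptional curves of $\sigma$, and $0<2g(C)-2<4$.
\end{proof}

The next lemma refines the computation in \cite[Section~2.6]{CCJ}.

\begin{lem}\label{lem:surface}
Let $A$ be a general member of a base point free linear system on $\Sigma$. Assume that $A$ is irreducible of genus $\gamma$ and that $n:=(H+A)A\ge2$.
Put $S:=\phi^{-1}(A)$. Then the fibration $S\to A$ descends to the minimal model $S_0$, and $K_{S_0}\equiv nC+G_0$ with $G_0:=\sigma_*(G|_S)$.
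Let $\kappa\in\frac12\mathbb{Z}$ be the minimum of $K_{S_0}\Gamma/C\Gamma$ over the horizontal components $\Gamma$ of $G_0$. Then
\begin{enumerate}[\upshape (a)]
\item $\kappa\ge\frac13(n+4\gamma-4)$ and $K_{S_0}^2=2n+K_{S_0}G_0\ge2n+2\kappa$;
\item if $\alpha>0$ and $H-\alpha A$ is effective, then $\xi\ge2\alpha/(\alpha+1)$.
\end{enumerate}
\end{lem}
\begin{proof}
By adjunction, $K_S\equiv nC+G|_S$. Hence $n\,\sigma(C)^2\le K_{S_0}\sigma(C)\le K_SC=2$.
If $K_{S_0}\sigma(C)=1$, then $\sigma(C)^2$ is odd and positive, contrary to $n\ge2$.
So $\sigma^*K_{S_0}C=2$, and $\sigma$ contracts only vertical curves. Now (b) follows from Proposition~\ref{prop:known}~(b).

Since $G_0C=2$, a horizontal component $\Gamma$ has multiplicity $c\le2$ in $G_0$ and degree $m:=C\Gamma\le2$.
The relative canonical class $\omega\equiv K_{S_0}-(2\gamma-2)C$ is nef by Arakelov's theorem, and $(\omega+\Gamma)\Gamma\ge0$ by the Hurwitz formula. Thus
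\[K_{S_0}\Gamma\ge nm+c\,\Gamma^2\ge nm-2\omega\Gamma=(n+4\gamma-4)m-2K_{S_0}\Gamma.\]
This proves (a).
\end{proof}

Take $A\in|H|$, so that $n=2\delta$ and $\gamma=b$. We get $\xi\ge1$.
Moreover $K_X^3\ge(N|_S)^2\ge\frac12N|_S\cdot\sigma^*K_{S_0}$, where $N|_S\equiv\delta C+Z|_S$ and $Z\le G$. Therefore
\begin{equation}\label{eq:lower}
K_X^3\ge\delta+\tfrac12\xi\kappa\ge\delta+\tfrac13\xi(\delta+2b-2)=\delta+\tfrac13\xi(6b+\varepsilon).
\end{equation}
If $H|_A$ were special, Clifford's theorem would give $K_X^3\ge\delta\ge2p_g-4$. So it is nonspecial and $p_g\le\delta+2-b$, that is,
\begin{equation}\label{eq:upper}
K_X^3\le2p_g-6\le\delta+2b+\varepsilon.
\end{equation}
Comparing \eqref{eq:lower} with \eqref{eq:upper} and using $\xi\ge1$, we obtain
\begin{equation}\label{eq:numerical}
\xi(6b+\varepsilon)\le6b+3\varepsilon,\qquad\varepsilon\ge0,\qquad p_g\ge3b+4.
\end{equation}

\begin{prop}\label{prop:image}
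One of the following holds.
\begin{enumerate}[\upshape (i)]
\item There is a ruling $\Sigma\to B$ whose fiber $l$ satisfies $Hl=1$.
\item There is a birational morphism $\Sigma\to\PP^2$ such that $H$ is the pullback of $\O(k)$, with $k=2$ or $3$.
\end{enumerate}
\end{prop}
\begin{proof}
We have $(2K_\Sigma+H)H=-6-\varepsilon$. This is close to the range treated by Hartshorne \cite{Har}, and we argue by adjunction theory.
Contract successively $(-1)$-curves of degree $0$ or $1$ with respect to the image of $H$, until none is left.
Let $(\Sigma',H')$ be the result, and let $r$ be the number of contracted curves of degree $1$.
Then $H'$ is nef and big, of arithmetic genus $b$, and
\[(2K_{\Sigma'}+H')H'=-6-\varepsilon-r.\]
By the cone theorem, $2K_{\Sigma'}+H'$ is negative on a $K_{\Sigma'}$-negative extremal ray. This ray is not spanned by a $(-1)$-curve.
So $\Sigma'$ is either $\PP^2$, or a $\PP^1$-bundle over a curve $B$ with fiber $l$ and $h:=H'l\in\{1,2,3\}$.
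Assume that (i) and (ii) both fail.

In the second case $h\ge2$, and $(hK_{\Sigma'}+2H')^2=0$ gives
\[6+\varepsilon+r=4h(1-g(B))-(1-\tfrac2h)H'^2.\]
So $\Sigma'$ is a Hirzebruch surface $\Sigma_e$. Write $H'=hs+cl$, where $s^2=-e$ and $c\ge he$.
If $e=1$, then $c\ge h+2$ by the choice of $\Sigma'$. If $e=0$, we choose the ruling so that $c\ge h$.
For $h=3$ these conditions give $H'^2=6c-9e\ge18$. There are thus two possibilities:
\begin{enumerate}[\upshape (1)]
\item $h=2$, $\varepsilon+r=2$ and $b=c-e-1\ge1$, where $b=1$ only for $(e,c)=(0,2)$ or $(2,4)$;
\item $h=3$, $\varepsilon=r=0$, $\delta=18$ and $b=4$.
\end{enumerate}

If $\Sigma'=\PP^2$ and $H'=\O(k)$, then $k(6-k)=6+\varepsilon+r$, so $2\le k\le4$.
If $r>0$, then, $H$ being nef, we may reorder the contractions so that the last one has degree $1$.
The lines through its center give a ruling of degree $h=k-1$.
If $r=0$, then $k=4$ because (ii) fails, and after blowing up a general point we have a ruling of degree $h=4$. This leaves:
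\begin{enumerate}[\upshape (1)]\setcounter{enumi}{2}
\item $k=3$, $h=2$, $b=1$, $r\ge1$ and $\varepsilon+r=3$;
\item $k=4$, $h\in\{3,4\}$, $b=3$ and $\varepsilon+r=2$.
\end{enumerate}

In all four cases $b\ge1$ and $\varepsilon\le2$. Also $\Sigma$ has a base point free pencil $|l|$ of rational curves with $h=Hl\ge2$ and $2(h+1)<3b+4\le h^0(H)$.
Hence $H-2l$ is effective, and $\xi\ge\frac43$ by Lemma~\ref{lem:surface}~(b).
Then \eqref{eq:numerical} gives $6b\le5\varepsilon$. So $b=1$, $\varepsilon=2$ and $\delta=8$, and $K_X^3\le12$ by \eqref{eq:upper}.
Only cases (1) and (3) remain.

In case (1), $r=0$ and $H=2A$, where $|A|$ is base point free, $A^2=2$ and $\gamma=0$.
Lemma~\ref{lem:surface}~(a) with $n=6$ gives $K_{S_0}^2\ge14$. By \eqref{eq:basic}, $K_X^3\ge\frac89\cdot14>12$.

In case (3), $r=1$ and $H$ is the pullback of $2s+3l$ from $\Sigma_1$. So $\xi\ge\frac32$.
The half-integer $\kappa$ in \eqref{eq:lower} is at least $\frac{16}3$, hence $K_X^3\ge8+\frac34\cdot\frac{11}2>12$.
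Both cases are impossible.
\end{proof}

\begin{prop}\label{prop:scroll}
In case {\upshape(i)} of Proposition~\ref{prop:image}, a general fiber $F=\phi^{-1}(l)$ of $Y\to B$ is a $(1,2)$-surface.
\end{prop}
\begin{proof}
Let $\sigma\colon F\to F_0$ be the minimal model. Since $K_F\ge M|_F\sim C$, we have $p_g(F)\ge2$.
If $\sigma^*K_{F_0}C=1$, then parity and the Hodge index theorem give $K_{F_0}^2=1$, and we are done.
Suppose that $\sigma^*K_{F_0}C=2$. As $\xi<2$, Proposition~\ref{prop:known}~(c) shows that $B=\PP^1$.

Choose a general flag $Y\supset F\supset C\ni o$.
For a nonzero rational section $\theta$ of $mK_Y$, let $\nu(\theta)\in\mathbb{Z}^3$ be the vector of its successive orders along the flag. We call $\nu(\theta)/m$ the \emph{value} of $\theta$.
The Okounkov body $\Delta$ of $K_Y$ is the closed convex hull of the values of the regular sections. Its Euclidean volume is $K_X^3/6$ by \cite[Theorem~A]{LM}.
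We first find some values of sections of $m(K_Y+F)$, viewed as rational sections of $mK_Y$.

The direct image of $\O_\Sigma(H)$ on $\PP^1$ is $\O(e_1)\oplus\O(e_2)$, with $0\le e_1\le e_2$ and $e_1+e_2+2=p_g$.
Let $t$ be an affine coordinate vanishing at the image of $F$, and let $x_1,x_2$ generate the two summands over the affine line.
Choose $c\in\CC$ so that $x_1-cx_2$ cuts out $C$ on $F$.
Multiplied by the equation of $G$, the elements $t^jx_2$ $(-1\le j\le e_2)$ and $t^j(x_1-cx_2)$ $(-1\le j\le e_1)$ are sections of $K_Y+F$.
Since $o\notin G$, their values include
\[(-1,0,0),\quad(e_2,0,0),\quad(-1,1,0),\quad(e_1,1,0).\]
These points span a trapezoid of area $p_g/2$.

The canonical divisor of the canonical model of $F$ is ample and has degree $2$ on the image of $C$.
So the image of $H^0(mK_F)$ in $H^0(mK_F|_C)$ has dimension $2m-O(1)$, and contains a nonzero section vanishing to order $2m-O(1)$ at $o$.
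By Proposition~\ref{prop:known}~(a), the point $(-1,0,2)$ is a limit of values of sections of $m(K_Y+F)$.

A rational convex combination of values is the value of a product of powers of the sections.
Moreover, a section of $m(K_Y+F)$ is a regular section of $mK_Y$ as soon as the first coordinate of its value is nonnegative.
Let $\Pi$ be the pyramid over the trapezoid with apex $(-1,0,2)$. It follows that $\Delta\supset\Pi\cap\{\nu_1\ge0\}$.

The volume of $\Pi$ is $p_g/3$. The set $\Pi\cap\{\nu_1\le0\}$ lies in the prism
\[[-1,0]\times\operatorname{conv}\{(0,0),(1,0),(0,2)\}\]
of volume $1$, and misses its vertex $(0,0,2)$. Hence $K_X^3>6(p_g/3-1)=2p_g-6$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
It remains to treat case (ii) of Proposition~\ref{prop:image}, where $(k,p_g)=(2,6)$ or $(3,10)$.
Let $A$ be the pullback of a general line. We use the notation of Lemma~\ref{lem:surface}.
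Thus $n=k+1$, $N=kS+Z$, $K_{S_0}\sim nC+G_0$ and $\xi\ge2k/n$. Put $D:=\pi_*S$.

\begin{lem}\label{lem:divisible}
\begin{enumerate}[\upshape (a)]
\item We have $K_{S_0}^2=2n$. The divisor $G_0$ is supported on $(-2)$-curves, and $G_0|_C=2w$ for a Weierstrass point $w$ of $C$.
\item We have $K_X\sim kD$ and $K_X^3=2k^3/n$.
\item The surface $D$ is the canonical model of $S$. If $\Cb\subset D$ is the image of $C$, then $K_D\sim n\Cb$, and
$\O_X(mD)/\O_X((m-1)D)\cong\O_D(m\Cb)$ for all $m\in\mathbb{Z}$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{eq:basic}, $\frac89K_{S_0}^2\le6$ if $k=2$, and $\frac{27}{16}K_{S_0}^2\le14$ if $k=3$. In both cases $K_{S_0}^2\le2n$.
Hence $K_{S_0}^2=2n$ and $K_{S_0}G_0=0$.
A horizontal component $\Gamma$ of $G_0$ of multiplicity $c$ satisfies $0=K_{S_0}\Gamma\ge n-2c$, so $c=2$.
Since $G_0|_C\sim K_C$, we obtain (a).

Let $\overline{S}$ be the canonical model of $S$, and let $\Cb$ be the image of $C$ on it. By (a), $K_{\overline S}\sim n\Cb$ and $\Cb^2=2/n$.
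Filtering by the order of vanishing along $S$ gives
\[h^0(mK_Y)\le\sum_{j\ge0}h^0(S,mK_S-(m+j)C)\le\sum_{j=0}^{km}h^0(\overline S,(km-j)\Cb)=\frac{2k^3}{n}\cdot\frac{m^3}6+O(m^2).\]
On the other hand, $K_X^3=kN^2S+N^2Z\ge2k^3/n+N^2Z$ by \eqref{eq:basic}.
So $K_X^3=2k^3/n$ and $N^2Z=0$. As $K_X$ is ample, $Z$ is $\pi$-exceptional. This proves (b).

In particular $D$ is $\QQ$-Cartier and ample, with $D^3=2/n$. It moves in the net defined by the lines of $\PP^2$.
Let $D'$ be a second general member.
The effective cycle $DD'$ has support $D\cap D'$, and contains the image $\pi(C)$ of a general fiber with coefficient $1$.
Since $D\,\pi(C)=\xi/k\ge D^3$, we get $D\cap D'=\pi(C)$.
So the net has finitely many base points, and by Bertini's theorem both $X$ and $D$ are smooth at all but finitely many points of $D$.

The sheaves $\O_X(mD)$ are Cohen--Macaulay by \cite[Corollary~5.25]{KM}. Their successive quotients therefore have depth $2$.
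It follows that $D$ is normal and that these quotients are the divisorial sheaves $\O_D(m\,\pi(C))$.
The divisor $K_D\sim nD|_D$ is ample, and $K_D^2=2n=\vol(K_S)$.
On the minimal resolution of $D$, the canonical divisor is the pullback of $K_D$ minus an effective divisor, which vanishes by \eqref{eq:FKL}.
Hence $D$ has Du Val singularities and $D=\overline S$.
\end{proof}

Put $R:=\bigoplus_{m\ge0}H^0(X,mD)$. Choose a basis $x_0,x_1,x_2\in R_1$ of the net such that $x_0$ defines $D$ and $x_1$ cuts out $\Cb$ on $D$.
The pullback of $\Cb$ to $S_0$ is $C+\frac1nG_0$. So restriction to $C$ gives an injection of sheaves
\begin{equation}\label{eq:Q}
Q_m:=\O_D(m\Cb)/\O_D((m-1)\Cb)\hookrightarrow\pi_*\O_C(\lfloor2m/n\rfloor w),
\end{equation}
which we normalize so that $x_2^m$ goes to the constant function $1$.

\begin{lem}\label{lem:y}
There is $y\in R_n$ whose restriction to $C$ is a function with a double pole at $w$.
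\end{lem}
\begin{proof}
We have $p_g(S_0)\ge h^0(nC)=n+1$.
If $|K_{S_0}|$ were composed with the genus $2$ pencil $|C|$, Xiao's inequality $K^2\ge4p_g-6$ for such surfaces \cite[\S5]{Xiao} would give $2n\ge4n-2$, which is false.
Hence $H^0(K_{S_0})\to H^0(K_C)$ is surjective.
The direct image of $\omega_{S_0}$ on $\PP^1$ is then a sum of line bundles of nonnegative degree. By the Leray spectral sequence, $H^1(D,n\Cb)=H^1(K_{S_0})=0$.

By \eqref{eq:Q}, $h^0(Q_m)=0$ for $m<0$, $h^0(Q_m)\le1$ for $0\le m<n$, and $h^0(Q_n)\le2$.
Thus $H^0(D,m\Cb)\to H^0(Q_m)$ is surjective for all $m\le n$.
So $H^1(D,(m-1)\Cb)\to H^1(D,m\Cb)$ is injective for these $m$, and $H^1(D,m\Cb)=0$ for all $m\le n$.

By duality and Serre vanishing, $H^1(X,mD)=0$ for $m\ll0$.
Ascending induction with Lemma~\ref{lem:divisible}~(c) now gives $H^1(X,(n-1)D)=0$.
Therefore both maps $R_n\to H^0(D,K_D)\to H^0(C,2w)$ are surjective.
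\end{proof}

\begin{prop}\label{prop:veronese}
The $3$-fold $X$ is a hypersurface of degree $4k+8$ in $\PP(1,1,1,k+1,2k+4)$.
\end{prop}
\begin{proof}
The hyperelliptic involution of the fibers of $\phi$ induces an automorphism of the canonical model $X$, which preserves every member of the net.
It acts on $R=R^+\oplus R^-$ and fixes $x_0,x_1,x_2$. After averaging we may take $y\in R^+$.

The invariant part of $\bigoplus_mH^0(C,\lfloor2m/n\rfloor w)$ is the polynomial ring $\CC[x_2,y]$.
Filter $R^+$ by the order along $D$, and then by the order along $\Cb$.
By \eqref{eq:Q}, the elements $x_0,x_1,x_2,y$ are algebraically independent, and the Hilbert series of $R^+$ is termwise at most $(1-t)^{-3}(1-t^n)^{-1}$.
Hence $R^+=\CC[x_0,x_1,x_2,y]$.

The ring $R$ is a normal domain, finite of degree $2$ over $R^+$. So $R^-$ is a reflexive $R^+$-module of rank one, and is therefore free.
Let $z$ be a homogeneous generator, of degree $v$. Then $R=R^+[z]/(z^2-g)$ for some $g\in R^+$ of degree $2v$.
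The canonical module of this hypersurface ring is $R(v-n-3)$. It also equals $\bigoplus_mH^0(K_X+mD)=R(k)$. Thus $v=2k+4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:dim3} and \ref{lem:dim1} and Propositions~\ref{prop:image}, \ref{prop:scroll} and \ref{prop:veronese}, one of the four cases occurs.
The volumes in (b) and (c) are given by Lemma~\ref{lem:divisible}~(b).
In case (a) the canonical map sends a general member of the pencil to a line or a point.
The canonical image is then a curve or a surface covered by lines.
It is a Veronese surface, which contains no line, in cases (b) and (c), and a $3$-fold in case (d). So the cases are mutually exclusive.
The second sentence of (a) is Proposition~\ref{prop:model}~(a) below.
\end{proof}

\section{Classification}
We first show that a Gorenstein fibration in $(1,2)$-surfaces is always of the form \eqref{eq:model}.
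The ring of a fiber is computed from a canonical curve, as in \cite{FPR} and \cite{CHPZ}. For the normal form, compare \cite{CP}.
Note that \eqref{eq:model} makes sense over a non-complete curve.

\begin{lem}\label{lem:simple}
Let $f\colon X_0\to B$ be a projective fibration over a smooth quasi-projective curve.
Assume that $X_0$ has Gorenstein canonical singularities, that $K_{X_0}$ is $f$-ample, and that the general fiber is the canonical model of a $(1,2)$-surface.
Then $X_0\cong X(W,a)$ over $B$ for some $W$ and $a$.
\end{lem}
\begin{proof}
Put $\omega:=\omega_{X_0/B}$, and let $F$ be any fiber. It is a Gorenstein scheme, and $\omega_F=\omega|_F$ is an ample line bundle with $\omega_F^2=1$.
So $F$ is irreducible and generically reduced, hence integral.
For $m\ge2$ the higher direct images of $\omega^m$ vanish by the Kawamata--Viehweg theorem.
Since $(1,2)$-surfaces are regular, \cite{Kol} gives $R^1f_*\omega=0$ and $R^2f_*\omega=\O_B$.
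Hence $f_*\omega^m$ commutes with base change, $h^0(\omega_F)=2$, and $H^1(\omega_F^m)=0$ for $m\ge1$. By duality, $H^1(\omega_F^m)=0$ for all $m$.

Let $x_0,x_1$ be a basis of $H^0(\omega_F)$, and let $C\subset F$ be the Cartier divisor $x_0=0$.
It has degree $1$, so it is an integral Gorenstein curve. As $\omega_C=\omega_F^2|_C$, its arithmetic genus is $2$.
The section $x_1|_C$ vanishes at a single reduced point $w$, which is therefore smooth on $C$, and $\omega_C=\O_C(2w)$.
The numbers $h^0(C,mw)$ for $m\ge0$ are $1,1,2,2,3,4,\dots$.
For the ring $R_F:=\bigoplus_mH^0(\omega_F^m)$ we conclude that $x_0,x_1$ is a regular sequence, and that
\begin{equation}\label{eq:fiber}
R_F/(x_0)=\bigoplus_mH^0(C,mw),\qquad R_F/(x_0,x_1)=\CC[u^2,u^5]\subset\CC[u]=\bigoplus_m\omega_F^m|_w.
\end{equation}

The base scheme $\Gamma$ of $f^*f_*\omega\to\omega$ meets every fiber in one reduced point. So it is a section, and $f$ is smooth along it.
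Put $\lambda:=\omega|_\Gamma$, viewed on $B$, and
\[\mathcal R:=\bigoplus_{m\ge0}f_*\omega^m\otimes\lambda^{-m},\qquad W:=\mathcal R_1.\]
Then $X_0=\operatorname{Proj}_B\mathcal R$. By \eqref{eq:fiber}, restriction to $\Gamma$ identifies $\mathcal R/W\mathcal R$ with $\O_B[u^2,u^5]$.

Locally on $B$, lift $u^2$ and $u^5$ to $y\in\mathcal R_2$ and $z\in\mathcal R_5$.
The monomials $y^i$ and $y^iz$ form a basis of $\mathcal R$ over $\Sym W$, since they do so on each fiber.
There is thus a single relation, and it is congruent to $z^2-y^5$ modulo $W$.
Completing the square and translating $y$, we bring it to the form \eqref{eq:model}.
Any other lifts are $y+b_2$ and $z+b_1y^2+b_3y+b_5$ with $b_i\in\Sym^iW$, and they satisfy a relation of this form only if all $b_i$ vanish.
So the normalized local sections $y$ and $z$ glue over $B$, and so do the coefficients $a_i$.
\end{proof}

\begin{prop}\label{prop:model}
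Let $X$ be a canonical $3$-fold with a pencil of $(1,2)$-surfaces.
\begin{enumerate}[\upshape (a)]
\item $X$ is birational to some $X(W,a)$.
\item If $X$ is Gorenstein, then it is the canonical model of some $X(W,a)$ with canonical singularities and nef canonical divisor.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\pi\colon Y\to X$ be a resolution on which the pencil is a fibration $Y\to B$. Let $X_0$ be the relative canonical model.
Its general fiber has Du Val singularities, so $X_0$ is Gorenstein over a dense open subset of $B$.
Apply Lemma~\ref{lem:simple} there, and shrink the open set so that $W$ is trivial.
The coefficients of the $a_i$ are then rational functions on $B$.
For a sufficiently large effective divisor $\Theta$ on $B$, the $a_i$ extend to sections of $\Sym^{2i}(\O_B(\Theta)^{\oplus2})$. This proves (a).

For (b), let $\sigma\colon F\to F_0$ be the minimal model of a general fiber of $Y\to B$.
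The divisor $\pi^*K_X|_F$ is nef and is at most $K_F$. By the Zariski decomposition, it is at most $\sigma^*K_{F_0}$.
It is also big and Cartier, so its square is at least $1=K_{F_0}^2$. By \eqref{eq:FKL}, $\pi^*K_X|_F=\sigma^*K_{F_0}$.
Proposition~\ref{prop:known}~(c) shows that $K_{X_0}$ is nef.
So $X_0\to X$ is a crepant morphism and $X_0$ is Gorenstein. Now Lemma~\ref{lem:simple} applies over the whole of $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
The $3$-folds in Theorem~\ref{thm:main}~(d) are Gorenstein because $|K_X|$ is base point free.
By Theorem~\ref{thm:example} and the base-point-free theorem, the canonical model of an admissible $X(W,a)$ is Gorenstein and satisfies $K^3\le2p_g-6$.

Conversely, let $X$ be Gorenstein with $K_X^3\le2p_g(X)-6$, and not as in (d).
Since $K_X^3$ is an integer, $X$ is in case (a) of Theorem~\ref{thm:main}. Take $X(W,a)$ as in Proposition~\ref{prop:model}~(b).
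The direct image of its relative dualizing sheaf is $\det W\otimes W$. This bundle has degree $3d$ and is nef by \cite{Fuj}, so $d\ge0$.
If $d=0$, the bundle is semistable of degree $0$, and its dual has at most two independent sections.
Then \eqref{eq:invariants} gives $p_g(X)\le2q$ and $0<K_X^3=6q-6\le4q-6$, which is absurd.

So $d>0$, and Lemma~\ref{lem:quotient}~(a) gives $p_g(X)=3d+2q-2$. Hence \eqref{eq:difference} holds and $d\ge q+2$.
If $q=0$, then Lemma~\ref{lem:quotient}~(b) and the nefness of the canonical divisor show that the summands of $W$ have degree at least $2-d$.
Thus $X(W,a)$ is admissible. Eliminating $d$ from the invariants gives the last formula of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:geography}]
The canonical model of a Gorenstein minimal $3$-fold of general type is Gorenstein, by the base-point-free theorem.
So (a) follows from Theorems~\ref{thm:example} and \ref{thm:classification} together with \eqref{eq:difference}.
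For (b), note that $p_g=3d+2q-2$ has an integer solution $d$ exactly when $q\equiv1-p_g\pmod3$.
For fixed $p_g$ the volume increases with $q$, and it is less than $2p_g-6$ exactly when $d\ge q+3$.
The value $2p_g-6$ is attained by Remark~\ref{rem:others}. All the examples used here are smooth with ample canonical divisor.
\end{proof}

\end{document}
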